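\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\title[Free boundaries for the infinity Laplacian]{Hausdorff measure and rectifiability of free boundaries for the infinity Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we study the free boundary in the zero obstacle problem and in the dead core problem for the infinity Laplacian, which was known to be porous. We prove, in every dimension, that it is rectifiable and has locally finite $(n-1)$-dimensional Hausdorff measure when the coefficient is Dini continuous. We also show that no weaker modulus of continuity suffices.
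\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $\Delta_\infty u=\langle D^2u\,\nabla u,\nabla u\rangle$ be the infinity Laplacian. We are concerned with nonnegative solutions of
\begin{equation}\label{eq}
\Delta_\infty u=f(x)\,u^\gamma\chi_{\{u>0\}}\quad\text{in }\Omega,
\end{equation}
where $f>0$ and $-1<\gamma<3$, and with the size of the free boundary $\Gamma=\Omega\cap\partial\{u>0\}$.

For $\gamma=0$ this is the zero obstacle problem of Rossi-Teixeira-Urbano \cite{RTU}. For $0<\gamma<3$ it is the dead core problem of Ara\'ujo-Leit\~ao-Teixeira \cite{ALT}, see also \cite{DT}. Negative exponents were considered in \cite{AS}. It was shown in \cite{RTU,ALT} that $\Gamma$ has locally finite $(n-\delta)$-dimensional Hausdorff measure for some small $\delta>0$. To our knowledge this has remained the best estimate, even when $n=2$ and $f\equiv1$. It leaves two questions unanswered.

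\begin{problem}\label{p1}
Does $\Gamma$ have locally finite $(n-1)$-dimensional Hausdorff measure, and is it rectifiable?
\end{problem}

\begin{problem}\label{p2}
If so, how much regularity of $f$ is needed?
\end{problem}

\subsection{Measure estimates through porosity}
The known estimate is obtained in three steps, as in the work \cite{KKPS} on the $p$-Laplacian. Put $\alpha=4/(3-\gamma)>1$, and suppose that $f$ lies between two positive constants.
\begin{itemize}
\item[1.] (Growth) If $z\in\Gamma$, then $\sup_{B_r(z)}u\le Cr^\alpha$.
\item[2.] (Nondegeneracy) If $z\in\Gamma$, then $\sup_{B_r(z)}u\ge cr^\alpha$.
\item[3.] (Porosity) Consequently $B_r(z)$ contains a ball of radius comparable to $r$ that misses $\Gamma$. The $r$-neighborhood of such a set has locally volume $O(r^\delta)$.
\end{itemize}
Porosity alone does not give $\delta=1$. For the Laplacian this exponent was reached by Caffarelli \cite{C}, and for the $p$-Laplacian with $p>2$ by Lee-Shahgholian \cite{LS}. Their arguments differentiate the equation and integrate by parts, and so they depend on a divergence structure that $\Delta_\infty$ lacks.

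\subsection{Formulation of problem \eqref{eq}}
Given a continuous $u:\Omega\to[0,\infty)$, we write
$$\Omega_+=\{u>0\},\qquad Z=\{u=0\},\qquad \Gamma=\Omega\cap\partial\Omega_+ .$$
The coefficient $f$ is a positive continuous function on $\Omega_+$. We use the following notion of solution, which covers all exponents at once.

\begin{definition}\label{sol}
The function $u$ is a solution of \eqref{eq} if
\begin{itemize}
\item[(i)] $\Delta_\infty\varphi(x)\ge f(x)u(x)^\gamma$ whenever $\varphi\in C^2$ touches $u$ from above at $x\in\Omega_+$, and the reverse inequality holds whenever $\varphi$ touches $u$ from below at $x\in\Omega_+$;
\item[(ii)] $\nabla\varphi(z)=0$ whenever $\varphi\in C^2$ touches $u$ from below at $z\in Z$.
\end{itemize}
\end{definition}

Condition (ii) is a weak form of $\nabla u=0$ on $Z$. It is automatic if $\Delta_\infty u$ is locally bounded above in $\Omega$ in the viscosity sense, as it is in the zero obstacle and dead core problems. Indeed, if $\varphi$ touches $u$ from below at $z\in Z$, then so does $\psi=\frac12\varphi+k\varphi^2$ for every $k>0$, and
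$$\Delta_\infty\psi(z)=\tfrac18\Delta_\infty\varphi(z)+\tfrac k2|\nabla\varphi(z)|^4 .$$

Our estimates involve $f$ only through its oscillation near the free boundary,
\begin{equation}\label{omega}
\omega(r)=\sup\big\{|\log f(x)-\log f(y)|:\ z\in\Gamma,\ x,y\in\Omega_+\cap B_r(z)\big\}.
\end{equation}This function is nondecreasing. It need not tend to $0$ with $r$.

\subsection{Main Results}
We begin with a volume estimate for the $r$-neighborhood of the free boundary, which is valid for every coefficient.

\begin{theorem}\label{layer}
There is $C=C(n)$ with the following property. If $u$ is a solution of \eqref{eq}, $B_{2R}(x_0)\subset\Omega$ and $0<r\le R$, then
\begin{equation}\label{main}
\big|(\Gamma\cap B_R(x_0))^r\big|\le C\,rR^{n-1}\exp\Big(C\int_r^R\frac{\omega(t)}{t}\,dt\Big).
\end{equation}
\end{theorem}

\begin{corollary}\label{cont}
If $f$ is positive and continuous in $\Omega$, then compact subsets of $\Gamma$ have upper Minkowski dimension at most $n-1$, and $\chi_{\Omega_+}\in W^{s,1}_{\rm loc}(\Omega)$ for every $s\in(0,1)$.
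\end{corollary}

Theorem \ref{layer} and its proof lead to the answer to Problem \ref{p1}.

\begin{theorem}\label{dini}
Let $u$ be a solution of \eqref{eq}, and suppose that $\omega(t)/t$ is integrable near $0$. Then $\Gamma$ is countably $(n-1)$-rectifiable and has locally finite $\HH^{n-1}$ measure. In particular $\Omega_+$ has locally finite perimeter in $\Omega$. At every $z\in\Omega\cap\partial^*\Omega_+$, with inner normal $\nu$,
\begin{equation}\label{expansion}
u(z+x)=c_\gamma\big(f(z)^{1/4}\,(x\cdot\nu)_+\big)^\alpha+o(|x|^\alpha),
\end{equation}
where $c_\gamma=(\alpha^3(\alpha-1))^{-\alpha/4}$ and $f(z)$ is the limit of $f$ at $z$.
\end{theorem}

More can be said for H\"older continuous and for constant coefficients.

\begin{theorem}\label{graphs}
Let $u$ be a solution of \eqref{eq}.
\begin{itemize}
\item[(i)] If $\sqrt{\omega(t)}/t$ is integrable near $0$, then $\Gamma$ is locally contained in at most $C(n)$ Lipschitz graphs.
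\item[(ii)] If $f$ is constant, $z\in\Gamma$ and $\overline B_{2t}(z)\subset\Omega$, then $z$ lies on the boundary of a ball of radius $t$ contained in $\Omega_+$.
\end{itemize}
\end{theorem}

\begin{remark}
The free boundary need not be smooth. If $K$ is closed and convex, then $u=c_\gamma\dist(\cdot,K)^\alpha$ is a solution with $f\equiv1$. To see this, note that $u\in C^1$, so that at a touching point $\Delta_\infty\varphi$ is determined by the restriction of $\varphi$ to the normal ray.
\end{remark}

Our last result answers Problem \ref{p2}. It shows that the exponential factor in \eqref{main} has the right form, and that the Dini condition is exactly what is needed.

\begin{theorem}\label{sharp}
Let $-1<\gamma<3$ and let $\sigma:(0,1]\to(0,1]$ be nondecreasing. There are a coefficient $f$ and a solution $u\in C^1(\R^2)$ of \eqref{eq}, both smooth in $\Omega_+$, such that $\Gamma$ is compact, $\omega\le\sigma$ on $(0,1]$, and
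\begin{equation}\label{lower}
|\Gamma^r|\ge c\,r\exp\Big(c\int_r^1\frac{\sigma(t)}t\,dt\Big),\qquad 0<r<1,
\end{equation}
with $c=c(\gamma)>0$. If $\int_0^1\sigma(t)\,dt/t=\infty$, then $\HH^1(\Gamma)=\infty$. If $\sigma(0+)=0$, then $f$, extended by $1$ on $Z$, is continuous in $\R^2$.
\end{theorem}

Examples in $\R^n$ are obtained by adding variables on which $u$ does not depend.

\subsection{Some further remarks}
We will see that growth and nondegeneracy hold with the \emph{same} constant, up to the oscillation of $f$, and that they can be propagated along a chain of points leaving the free boundary. The holes given by porosity then become almost tangent to $\Gamma$, and almost nested from one scale to the next. The perimeter of their union grows at most by a factor $1+C\omega$ when the scale is halved.

Comparison with cones and the increase of slopes along chains go back to Crandall-Evans-Gariepy \cite{CEG}, and radial barriers for inhomogeneous equations to Lu-Wang \cite{LW}. The first integral behind Lemma \ref{cone} is a version of the $P$-function used by Crasta-Fragal\`a \cite{CF1}, who also related the Bernoulli problem for $\Delta_\infty$ to distance functions \cite{CF2}. Perimeter bounds under interior ball or cone conditions are familiar in front propagation \cite{ACM,BCLM}. Theorem \ref{sharp} is a snowflake construction, compare \cite{DaT}. For the role of the Dini condition in the classical obstacle problem, see Blank \cite{B}.

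The paper \cite{RTU} also treats infinity harmonic functions lying above a general obstacle. Since the operator is nonlinear, that problem does not reduce to \eqref{eq}, and we make no claim about it.

\subsection{Notations}
For $A\subset\R^n$ and $r>0$ we set $A^r=\{x:\dist(x,A)<r\}$, and $A^0=A$. Balls are open unless marked by a bar. We write $|A|$ for the Lebesgue measure, $P(A)$ for the perimeter, $P(A,O)$ for the perimeter in $O$, and $\partial^*A$ for the reduced boundary. Standard facts on perimeter are taken from \cite{AFP}. In Sections 2--4 the constants $c,C>0$ depend only on $n$.

\section{Preliminaries on cones and slopes}

Until the end of Section 4, $u$ is a solution of \eqref{eq}. We first introduce the changes of unknown that turn radial solutions into cones.

\begin{definition}
Let $H(s)=\frac4{1+\gamma}s^{1+\gamma}$. For $b\in\R$ and $s\ge0$ put
$$\Theta_b(s)=\int_{\{0<\tau<s,\ H(\tau)>b\}}(H(\tau)-b)^{-1/4}\,d\tau .$$
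We write $v=\Theta_0(u)$, so that $u=c_\gamma v^\alpha$, and we define the descending slope
$$S(y)=\limsup_{x\to y}\frac{v(y)-v(x)}{|y-x|}.$$
\end{definition}

\begin{remark}\label{conv}
$\Theta_b\to\Theta_0$ uniformly on bounded intervals as $b\to0$.
\end{remark}

\begin{proof}
For $b<0$ use monotone convergence. For $b>0$, scaling shows that the set $\{H\le2b\}$ contributes $O(b^{\frac1{1+\gamma}-\frac14})=o(1)$ to both $\Theta_b$ and $\Theta_0$. On $\{H>2b\}$ the integrand is dominated by the locally integrable function $2^{1/4}H^{-1/4}$.
\end{proof}

The equation in $\Omega_+$ enters only through the next lemma.

\begin{lemma}\label{cone}
Let $\lambda>0$, $b\in\R$, $w=\Theta_b(u)$, and let $y\in\Omega\setminus\{x\}$ satisfy $w(y)>0$.
\begin{itemize}
\item[(i)] If $w-\lambda|\cdot-x|$ has a local maximum at $y$, then $f(y)\le\lambda^4$.
\item[(ii)] If $w+\lambda|\cdot-x|$ has a local minimum at $y$, then $f(y)\ge\lambda^4$.
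\end{itemize}
\end{lemma}

\begin{proof}
Since $w(y)>0$, we have $u(y)>0$ and $H(u(y))>b$. So $\Theta_b$ has a smooth increasing inverse $\Psi$ near $w(y)$. Differentiating $(\Psi')^4=H(\Psi)-b$ gives $(\Psi')^2\Psi''=\Psi^\gamma$. Hence the functions
$$\varphi_\pm=\Psi\big(w(y)\pm\lambda(|\cdot-x|-|y-x|)\big)$$
are smooth near $y$ and satisfy $\Delta_\infty\varphi_\pm=\lambda^4\varphi_\pm^\gamma$. In case (i), $\varphi_+$ touches $u$ from above at $y$. In case (ii), $\varphi_-$ touches $u$ from below at $y$. Now apply Definition \ref{sol}(i).
\end{proof}

This gives the growth estimate with its best constant.

\begin{proposition}\label{growth}
Let $x\in\Omega_+$ and $d=\dist(x,Z)<\infty$. Suppose that $\overline B_d(x)\subset\Omega$ and $f\le\Lambda^4$ in $B_d(x)$, where $\Lambda>0$. Then $v(x)\le\Lambda d$, and
\begin{equation}\label{lip}
v(x)\le v(y)+\Lambda|x-y|\qquad\text{for all }y\in\Omega.
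\end{equation}
\end{proposition}

\begin{proof}
Take $z\in Z\cap\partial B_d(x)$, $\lambda>\Lambda$ and $b<0$. Consider the minimum of $F=\Theta_b(u)+\lambda|\cdot-x|$ over $\overline B_d(x)$. By Lemma \ref{cone}(ii) it is not attained in $B_d(x)\setminus\{x\}$.

Suppose that it is attained on $\partial B_d(x)$. Then it equals $F(z)=\lambda d$. As $\Theta_b(s)\le|b|^{-1/4}s$, we obtain
$$u(y)\ge|b|^{1/4}\lambda\,(d-|y-x|)$$
in $\overline B_d(x)$. The same inequality is trivial outside this ball. The right hand side therefore touches $u$ from below at $z$ with a nonzero gradient, which contradicts Definition \ref{sol}(ii).

Thus $F(x)\le F(y)$ for $y\in\overline B_d(x)$. Letting $b\to0$ and $\lambda\to\Lambda$, we get \eqref{lip} for these $y$. The choice $y=z$ gives $v(x)\le\Lambda d$, which in turn gives \eqref{lip} for $|y-x|>d$.
\end{proof}

The matching lower bound is stated in a form that can be iterated.

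\begin{proposition}\label{ascent}
Let $\overline B_\rho(y)\subset\Omega$ and $f\ge\lambda^4$ in $\Omega_+\cap B_\rho(y)$, where $\lambda>0$. Suppose that $y\in\Gamma$ or that $S(y)\ge\lambda$. Then there is $y'\in\partial B_\rho(y)$ such that
$$v(y')\ge v(y)+\lambda\rho\qquad\text{and}\qquad S(y')\ge\lambda .$$
\end{proposition}

\begin{proof}
Fix $0<\mu<\lambda$. We claim that there are $b_i\ge0$ with $b_i\to0$, and points $x_i,x_i'\to y$, such that $w_i=\Theta_{b_i}(u)$ satisfies
\begin{equation}\label{pair}
w_i(x_i)-w_i(x_i')>\mu|x_i-x_i'|.
\end{equation}
If $S(y)\ge\lambda$, this holds with $b_i=0$ and $x_i=y$.

If $y\in\Gamma$, take $p\in\Omega_+$ close to $y$ and divide the segment $[y,p]$ into $k$ equal parts. The endpoints $x',x$ of one part satisfy $u(x)\ge u(x')+u(p)/k$. With $b=H(u(x'))$ we have $\Theta_b(u(x'))=0$ and
$$\frac{\Theta_b(u(x))}{|x-x'|}\ge\frac{u(p)}{|p-y|}\Big(H\big(u(x')+u(p)/k\big)-H(u(x'))\Big)^{-1/4}.$$
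Since $H$ is uniformly continuous on bounded intervals, this exceeds $\mu$ for $k$ large. Letting $p\to y$ proves the claim.

For large $i$, consider $F_i=w_i-\mu|\cdot-x_i'|$ on $\overline B_\rho(y)$. By \eqref{pair}, $\max F_i>F_i(x_i')\ge0$. A maximum point is thus different from $x_i'$, and $w_i$ is positive there. By Lemma \ref{cone}(i) it lies on $\partial B_\rho(y)$. Let $i\to\infty$, using Remark \ref{conv}, and then $\mu\to\lambda$. We find $y'\in\partial B_\rho(y)$ with
$$v(y')-\lambda\rho\ge v(x)-\lambda|x-y|\qquad\text{for all }x\in\overline B_\rho(y).$$
Taking $x=y$ gives the first assertion. Taking $x$ on the segment $[y,y']$ gives $v(y')-v(x)\ge\lambda|y'-x|$, and hence the second.
\end{proof}

\section{Proof of Theorem \ref{layer}}

Let $t_0>0$ satisfy $\omega(2t_0)\le2$, and set
\begin{equation}\label{scales}
t_j=2^{-j}t_0,\qquad \epsilon_j=\tfrac14\omega(2t_j)\le\tfrac12 .
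\end{equation}
The proof rests on two lemmas. The first contains all that we need from the equation, and the second is purely geometric.

\begin{lemma}\label{chain}
If $z\in\Gamma$ and $\overline B_{2t_0}(z)\subset\Omega$, there are points $y_0,y_1,\dots$ such that for all $j\ge0$,
\begin{equation}\label{ch}
|y_j-z|\le t_j,\qquad |y_j-y_{j+1}|\le t_{j+1},\qquad \dist(y_j,Z)\ge(1-\epsilon_j)t_j .
\end{equation}
\end{lemma}

We call such a sequence a \emph{chain} for $z$.

\begin{lemma}\label{balls}
Let $\mathcal U_\rho$ be the class of bounded sets that are unions of balls of radii at least $\rho$, and let $U\in\mathcal U_\rho$.
\begin{itemize}
\item[(i)] $P(U)\le P(V)+\frac n\rho|U\setminus V|$ for every measurable $V\subset U$. In particular $P(U)\le\frac n\rho|U|$.
\item[(ii)] If $U'\in\mathcal U_\rho$ and $U\subset U'\subset U^s$, then $P(U')\le e^{ns/\rho}P(U)$.
\end{itemize}
\end{lemma}

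Part (i) is a standard consequence of the submodularity of perimeter, and we include its short proof.

\begin{proof}[Proof of Lemma \ref{chain}]
Let $\lambda_j$ and $\Lambda_j$ be the infimum and the supremum of $f^{1/4}$ over $\Omega_+\cap B_{2t_j}(z)$. Then $0<\lambda_j\le\lambda_{j+1}$ and $\lambda_j/\Lambda_j\ge e^{-\epsilon_j}\ge1-\epsilon_j$.

Fix $J$. We construct $y_J,y_{J-1},\dots,y_0$ with
\begin{equation}\label{ind}
|y_j-z|\le t_j,\qquad v(y_j)\ge\lambda_jt_j,\qquad S(y_j)\ge\lambda_j .
\end{equation}
The point $y_J$ is given by Proposition \ref{ascent} in $B_{t_J}(z)$. Suppose that $y_{j+1}$ has been found. Then $B_{t_{j+1}}(y_{j+1})\subset B_{t_j}(z)$ and $S(y_{j+1})\ge\lambda_j$. Proposition \ref{ascent} gives $y_j\in\partial B_{t_{j+1}}(y_{j+1})$ with $S(y_j)\ge\lambda_j$ and
$$v(y_j)\ge\lambda_{j+1}t_{j+1}+\lambda_jt_{j+1}\ge\lambda_jt_j .$$
This proves \eqref{ind}.

Next, $d=\dist(y_j,Z)\le t_j$, so $B_d(y_j)\subset B_{2t_j}(z)$. By Proposition \ref{growth},
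$$\lambda_jt_j\le v(y_j)\le\Lambda_jd .$$
Hence \eqref{ch} holds for $j<J$. Letting $J\to\infty$ along a diagonal subsequence, we obtain a chain.
\end{proof}

\begin{proof}[Proof of Lemma \ref{balls}]
(i) We may assume $P(V)<\infty$. Let $B$ be a ball with center $a$ and radius $r\ge\rho$. The divergence theorem for the field $(x-a)/r$ gives $P(V\cap B)\ge\frac nr|V\cap B|$, while $P(B)=\frac nr|B|$. Therefore
$$P(V\cup B)\le P(V)+P(B)-P(V\cap B)\le P(V)+\frac n\rho|B\setminus V|.$$
The set $U$ is a countable union of such balls. Add them to $V$ one at a time, and use the lower semicontinuity of perimeter.

(ii) If $x\in\partial U$ and $r<\rho$, then $U\cap B_r(x)$ contains a ball of radius $r/4$. So $|\partial U|=0$ by the Lebesgue density theorem. Put $\psi(s)=P(U)+\frac n\rho|U^s\setminus U|$. Since $U^\tau\in\mathcal U_\rho$, the coarea formula and (i) give
$$\psi(s)=P(U)+\frac n\rho\int_0^sP(U^\tau)\,d\tau\le P(U)+\frac n\rho\int_0^s\psi(\tau)\,d\tau .$$
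By Gronwall's inequality $\psi(s)\le e^{ns/\rho}P(U)$. Finally, (i) applied to $U'$ gives $P(U')\le\psi(s)$.
\end{proof}

We now combine the two lemmas. Let $\overline B_{3t_0}(x)\subset\Omega$ and $A\subset\Gamma\cap\overline B_{t_0}(x)$. Choose a chain $(y_j(z))$ for each $z\in A$. For $0\le i\le J$ define
\begin{equation}\label{sets}
U_{i,J}=\bigcup_{j\le i}\ \bigcup_{z\in A}B_{r_{j,J}}(y_j(z)),\qquad r_{j,J}=(1-\epsilon_j)t_j-\frac{t_J}4,\qquad V_J=U_{J,J}.
\end{equation}

\begin{proposition}\label{approx}
With this notation, $P(U_{0,J})\le Ct_0^{n-1}$ and
\begin{equation}\label{upperP}
P(V_J)\le\exp\Big(8n\sum_{j<J}\epsilon_j\Big)P(U_{0,J}).
\end{equation}
Moreover $A$ can be covered by $N_J$ balls of radius $4t_J$, where
\begin{equation}\label{lowerP}
N_J\,t_J^{n-1}\le C\,P(V_J,A^{2t_J}).
\end{equation}
\end{proposition}

\begin{proof}
For $j\le J$ we have $r_{j,J}\ge t_j/4$, so $U_{i,J}\in\mathcal U_{t_i/4}$. As $U_{0,J}\subset B_{3t_0}(x)$, the first bound follows from Lemma \ref{balls}(i).

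Let $i<J$. By \eqref{ch}, the ball of radius $r_{i+1,J}$ around $y_{i+1}(z)$ lies in the ball around $y_i(z)$ of radius
$$t_{i+1}+r_{i+1,J}\le t_i-\frac{t_J}4=r_{i,J}+\epsilon_it_i .$$
Thus $U_{i,J}\subset U_{i+1,J}\subset(U_{i,J})^{\epsilon_it_i}$. Lemma \ref{balls}(ii) with $\rho=t_i/8$ gives $P(U_{i+1,J})\le e^{8n\epsilon_i}P(U_{i,J})$, and \eqref{upperP} follows.

Let $z\in A$. Since $z\in Z$, the last inequality in \eqref{ch}, applied to all the chains, shows that $B_{t_J/4}(z)$ does not meet $V_J$. On the other hand, $B_{t_J/4}(y_J(z))\subset V_J\cap B_{2t_J}(z)$. By the relative isoperimetric inequality,
$$P(V_J,B_{2t_J}(z))\ge c\,t_J^{n-1}.$$
Summing over a maximal $4t_J$-separated subset of $A$ gives \eqref{lowerP}.
\end{proof}

It remains to deal with the scales at which $\omega$ is large.

\begin{proof}[Proof of Theorem \ref{layer}]
Let $I=\int_r^R\omega(t)\,dt/t$. Set $t_0=2^Jr$, where $J\ge0$ is the largest integer for which $4t_0\le R$ and $\omega(2t_0)\le2$. If there is no such integer, set $t_0=r$. In both cases, either $8t_0>R$ or $\omega>2$ on $[4t_0,R]$. Hence
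\begin{equation}\label{large}
R/t_0\le8e^{I}.
\end{equation}

Cover $\Gamma\cap B_R(x_0)$ by at most $C(R/t_0)^n$ sets $A=\Gamma\cap\overline B_{t_0}(x)$ with $x\in B_R(x_0)$. Each of them satisfies
\begin{equation}\label{piece}
|A^r|\le C\,r\,t_0^{n-1}e^{CI}.
\end{equation}
This is trivial if $t_0=r$. Otherwise $\overline B_{3t_0}(x)\subset\Omega$ and $t_J=r$, and \eqref{piece} follows from Proposition \ref{approx}, because $|A^r|\le CN_Jr^n$ and
$$\sum_{j<J}\omega(2t_j)\le\frac1{\log2}\int_{4r}^{4t_0}\frac{\omega(t)}t\,dt\le\frac I{\log 2}.$$
Summing \eqref{piece} over the covering and using \eqref{large}, we arrive at \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cont}]
Replacing $\Omega$ by a relatively compact open subset, we may assume that $\omega$ is bounded and $\omega(0+)=0$. Let $B=B_R(x_0)$ with $B_{2R}(x_0)\subset\Omega$. By \eqref{main}, $|(\Gamma\cap B)^r|=O(r^\delta)$ for every $\delta<1$, which is the dimension bound.

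The passage to fractional Sobolev regularity is the computation in \cite[Corollary 3.3]{DLW}. If $x,y\in B$ and $\chi_{\Omega_+}(x)\ne\chi_{\Omega_+}(y)$, then the segment $[x,y]$ meets $\Gamma$. In polar coordinates we get
$$\int_B\int_B\frac{|\chi_{\Omega_+}(x)-\chi_{\Omega_+}(y)|}{|x-y|^{n+s}}\,dy\,dx\le C\int_0^{2R}\frac{|(\Gamma\cap B)^{2r}|}{r^{1+s}}\,dr,$$
and the last integral is seen to be finite by taking $\delta>s$.
\end{proof}

\section{Rectifiability and blow-ups of the free boundary}

This section contains the proofs of Theorems \ref{dini} and \ref{graphs}. The zero set may have density zero on a large part of $\Gamma$, so rectifiability does not follow from the finiteness of the perimeter of $\Omega_+$. We show instead that the sets $V_J$ lose almost no perimeter in the limit.

\begin{proof}[Proof of Theorem \ref{dini}]
By \eqref{main}, $|(\Gamma\cap B_R(x_0))^r|=O(r)$ for every $x_0\in\Omega$ and all small $R$. Thus $\Gamma$ has locally finite $\HH^{n-1}$ measure, and $\Omega_+$ has locally finite perimeter by \cite[Proposition 3.62]{AFP}.

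\medskip
\noindent{\it Claim} 1: Every compact purely $(n-1)$-unrectifiable set $E\subset\Gamma$ is $\HH^{n-1}$-null.

Fix $x\in E$ and a small $t_0$. In the notation \eqref{scales}, put
$$\tau=\sum_{j\ge0}\epsilon_j\le C\int_0^{4t_0}\frac{\omega(t)}t\,dt .$$
We may assume that $\tau\le1/8$ and $\overline B_{3t_0}(x)\subset\Omega$. Cover $\overline B_{2t_0}(x)$ by at most $C$ balls $\overline B_{t_0/2}(p)$. For one of these balls, let $A$ be the set of points of $E\cap\overline B_{t_0}(x)$ that have a chain with $y_0\in\overline B_{t_0/2}(p)$. Since \eqref{ch} passes to limits, $A$ is compact. By Lemma \ref{chain}, these sets $A$ cover $E\cap\overline B_{t_0}(x)$.

Use chains with $y_0\in\overline B_{t_0/2}(p)$ in \eqref{sets}. The sets $V_J$ increase to a bounded set $V$, and $P(V)\le Ct_0^{n-1}$ by Proposition \ref{approx}. For $s>0$, the open set $O_s=\{\dist(\cdot,A)>s\}$ is disjoint from $A^{2t_J}$ when $J$ is large. By \eqref{lowerP} and lower semicontinuity in $O_s$,
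$$c\,\HH^{n-1}(A)+P(V,O_s)\le\liminf_{J\to\infty}P(V_J).$$
By De Giorgi's theorem $\partial^*V$ is rectifiable, so $P(V,A)=\HH^{n-1}(A\cap\partial^*V)=0$. Letting $s\to0$ and using \eqref{upperP}, we get
\begin{equation}\label{drop}
c\,\HH^{n-1}(A)+P(V)\le e^{8n\tau}\liminf_{J\to\infty}P(U_{0,J}).
\end{equation}

To bound the right hand side, write $r_{0,J}=(1-\eta)t_0$ with $\eta=\epsilon_0+2^{-J-2}<1/2$, and let $T(\xi)=p+(1-2\eta)(\xi-p)$. The balls $B_{t_j}(y_j(z))$ decrease with $j$, so every $\xi\in V$ lies in some ball $B_{t_0}(y_0(z))$. Then
$$|T(\xi)-y_0(z)|\le(1-2\eta)|\xi-y_0(z)|+2\eta|p-y_0(z)|<(1-\eta)t_0 .$$
Hence $T(V)\subset U_{0,J}\subset V$, and Lemma \ref{balls}(i) yields
$$P(U_{0,J})\le P(T(V))+\frac{4n}{t_0}\big(|V|-|T(V)|\big)\le P(V)+C\eta\,t_0^{n-1}.$$
Inserting this in \eqref{drop}, we find $\HH^{n-1}(A)\le C\tau t_0^{n-1}$. Summing over the covering,
$$\HH^{n-1}(E\cap\overline B_{t_0}(x))\le C\tau t_0^{n-1}=o(t_0^{n-1})\qquad\text{as }t_0\to0 .$$
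A set of finite $\HH^{n-1}$ measure has positive upper density at almost all of its points \cite[Theorem 6.2]{M}. This proves Claim 1.

Being of locally finite measure, $\Gamma$ is the union of a rectifiable and a purely unrectifiable Borel set \cite[Theorem 15.6]{M}. The latter is null by Claim 1 and inner regularity. So $\Gamma$ is rectifiable.

\medskip
\noindent{\it Claim} 2: The expansion \eqref{expansion} holds.

Since $\omega(0+)=0$, $f$ has a positive finite limit $f(z)=\lambda^4$ at $z$. Let $v_t(x)=v(z+tx)/t$. By \eqref{lip}, on each fixed ball $v_t$ is Lipschitz with constant at most $\lambda+o(1)$ as $t\to0$. Let $w$ be a locally uniform limit along a sequence $t\to0$.

The sets $\{v_t>0\}$ converge locally in measure to $\{x\cdot\nu>0\}$. Hence $w=0$ on $\{x\cdot\nu\le0\}$, and so $w(x)\le\lambda(x\cdot\nu)_+$. For the same reason, every $\xi\in\nu^\perp$ is a limit of points of $\partial\{v_t>0\}$. Proposition \ref{ascent}, applied at these points, gives $\max_{\partial B_\rho(\xi)}w\ge\lambda\rho$ for all $\rho>0$. In view of the upper bound, the value $\lambda\rho$ can only be reached at $\xi+\rho\nu$. Thus $w(x)=\lambda(x\cdot\nu)_+$, whatever the sequence. As $u=c_\gamma v^\alpha$, this is \eqref{expansion}.
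\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
(i) Fix $x\in\Gamma$, and take $t_0$ so small that $\overline B_{3t_0}(x)\subset\Omega$ and $\sum_j\sqrt{2\epsilon_j}\le1/8$. Given a chain for $z\in\Gamma\cap B_{t_0/2}(x)$, put $e_j=(y_j-z)/t_j$. By \eqref{ch},
$$1-\epsilon_j\le|e_j|\le1,\qquad|2e_j-e_{j+1}|\le1 .$$
The parallelogram law gives $|e_j-e_{j+1}|^2\le1-|e_j|^2\le2\epsilon_j$, so $|e_j-e_0|\le1/8$ for all $j$. Choose $e$, from a fixed finite $\frac18$-net of the unit sphere, with $|e-e_0|\le1/4$. Then
$$B_{t_j/2}(z+t_je)\subset B_{(1-\epsilon_j)t_j}(y_j)\subset\Omega_+\qquad\text{for all }j .$$
If $0<|\xi|\le t_0$ and $\big|\xi/|\xi|-e\big|<1/8$, pick $j$ with $\frac23t_j\le|\xi|\le\frac43t_j$. Then $|\xi-t_je|<t_j/2$, and so $z+\xi\in\Omega_+$.

Consequently, if two distinct points $z,z'$ of $\Gamma\cap B_{t_0/2}(x)$ are assigned the same $e$, the direction of $z-z'$ is at distance at least $1/8$ from $\pm e$. These points therefore lie on one Lipschitz graph over $e^\perp$.

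(ii) Here all $\epsilon_j$ vanish. Apply Lemma \ref{chain} with $t_0=t$, and take the ball $B_t(y_0)$.
\end{proof}

\section{Optimality of the Dini condition}

We will glue together the distance functions of a sequence of increasingly wavy curves. A wave of slope $\sqrt\beta$ adds a proportion of order $\beta$ to the length. We will see that it also changes the coefficient by no more than $O(\beta)$.

We say that $D\subset\R^2$ is \emph{$\ell$-regular} if it is the exterior of a smooth Jordan curve, and each point of $\partial D$ is touched by a disk of radius $\ell$ contained in $D$ and by another one disjoint from $D$. Let $d_D$ be the signed distance to $\partial D$, positive in $D$. Recall that the curvature of $\partial D$ is then at most $1/\ell$ in absolute value, and that normal coordinates parametrize $\{|d_D|<\ell\}$. In this set $d_D$ is smooth, and
\begin{equation}\label{dist}
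|\nabla d_D|=1,\qquad D^2d_D\,\nabla d_D=0,\qquad|D^2d_D|\le\frac1{\ell-|d_D|}.
\end{equation}

\begin{lemma}\label{wave}
There are absolute constants $N\ge8$ and $c_0>0$ such that the following holds. If $D$ is $N\ell$-regular and $0<\beta\le1/16$, then there is an $\ell$-regular $D'$ with
$$d_D-\beta\ell\le d_{D'}\le d_D\qquad\text{and}\qquad\HH^1(\partial D')\ge e^{c_0\beta}\HH^1(\partial D).$$
\end{lemma}

\begin{proof}
Fix $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$ and $\psi=1$ on $B_{1/2}$. Fix $K\ge1$ with $|\nabla\psi|\le K$ and $|D^2\psi|\le K^2/4$. Put
$$c_1=\frac1{400K^2},\qquad N=\frac4{c_1},\qquad a=\beta\ell,\qquad\rho=K\sqrt\beta\,\ell .$$
Let $x_1,\dots,x_m$ be a maximal $6\rho$-separated subset of $\partial D$, and set
$$F(x)=d_D(x)-a\sum_{i=1}^m\psi\Big(\frac{x-x_i}\rho\Big),\qquad D'=\{F>0\}.$$
The terms of the sum have disjoint supports. Thus $\{d_D>a\}\subset D'\subset D$, which gives the bounds on $d_{D'}$.

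In $\{|d_D|<N\ell/2\}$ we have
$$\nabla F\cdot\nabla d_D\ge\frac12,\qquad|D^2F|\le\frac2{N\ell}+\frac1{4\ell}\le\frac1{2\ell}.$$
By the first inequality, $\partial D'$ is the normal graph over $\partial D$ of a smooth function $g$ with $0\le g\le a$. Let $x\in\partial D'$ and $\nu=\nabla F(x)/|\nabla F(x)|$. If $y\in B_\ell(x\pm\ell\nu)$, then $\pm\nu\cdot(y-x)>|y-x|^2/(2\ell)$, and Taylor's formula gives $\pm F(y)>0$. Hence $D'$ is $\ell$-regular.

Let $L=\HH^1(\partial D)$. The normal segments of length $2\rho$ centered on $\partial D\cap B_{6\rho}(x_i)$ are disjoint and lie in $B_{7\rho}(x_i)$. Comparing areas, we see that this part of $\partial D$ has length at most $80\rho$. Therefore $m\ge L/(80\rho)$.

Consider the arcs of $\partial D$ of length $2\rho$ that start at the points $x_i$. They are disjoint. At $x_i$ we have $g=a$, since $a<\rho/2$. By the curvature bound, the other endpoint is at distance between $\rho$ and $2\rho$ from $x_i$, and so $g=0$ there. On each arc, with arclength $s$,
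$$\int\sqrt{1+(g')^2}\,ds\ge\sqrt{4\rho^2+a^2}\ge2\rho+\frac{a^2}{5\rho}.$$
If $\kappa$ is the signed curvature of $\partial D$, then $|\kappa g|\le\beta/N$, and we conclude that
$$\HH^1(\partial D')=\int_0^L\sqrt{(1-\kappa g)^2+(g')^2}\,ds\ge\Big(1-\frac\beta N\Big)(1+c_1\beta)L\ge e^{c_1\beta/4}L .$$
This proves the lemma with $c_0=c_1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $0<\eta\le1/16$ be chosen later, depending only on $\gamma$. Put
$$\ell_j=N^{-j},\qquad\beta_j=\eta\,\sigma(\ell_{j+1}/8),\qquad a_j=\beta_j\ell_{j+1}.$$
Starting from $D_0=\{|x|>1\}$, Lemma \ref{wave} produces $\ell_j$-regular domains $D_j$. Their signed distances $d_j$ and boundary lengths $L_j$ satisfy
\begin{equation}\label{iter}
d_j-a_j\le d_{j+1}\le d_j,\qquad L_j\ge\exp\Big(c_0\sum_{i<j}\beta_i\Big).
\end{equation}
Since $a_{j+1}\le a_j/N$, the functions $d_j$ decrease to a $1$-Lipschitz function $d$, and
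\begin{equation}\label{tail}
0\le d_j-d\le2a_j\le\ell_{j+1}/8 .
\end{equation}
Set $\Omega_+=\{d>0\}$ and $\Gamma=\partial\Omega_+$. Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. In $\Omega_+$ define
$$v=d_0+\sum_{j\ge0}\chi(d_j/\ell_{j+1})\,(d_{j+1}-d_j),\qquad u=c_\gamma v^\alpha,$$
and let $u=0$ elsewhere.

\medskip
\noindent{\it Claim} 1: $u$ is a solution of \eqref{eq} with $\omega\le\sigma$.

Given $x\in\Omega_+$, let $j$ be the least index with $d_j(x)\ge\ell_{j+1}/4$. Write $\ell=\ell_{j+1}$, $\beta=\beta_j$ and $h=d_{j+1}-d_j$. Near $x$, the cutoffs of index $i<j$ are equal to $1$. Those of index $i>j$ vanish, since $d_i\ge d$ and $d(x)\ge\ell/8>\ell_{j+2}/2$ by \eqref{tail}. So near $x$,
\begin{equation}\label{local}
v=d_j+\chi(d_j/\ell)\,h .
\end{equation}
In particular $d(x)\le v(x)\le2d(x)$. The function $d_j$ is smooth near $x$, because either $j=0$ or $0<d_j(x)\le d_{j-1}(x)<\ell_j/4$. If $d_j(x)>\ell/2$, then $v=d_j$ near $x$, so that $|\nabla v|=1$ and $\Delta_\infty v=0$.

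Suppose now that $\ell/4\le d_j(x)\le\ell/2$. By \eqref{dist} and \eqref{iter}, in $B_{\ell/4}(x)$ the functions $d_j$ and $d_{j+1}$ are smooth, their Hessians are $O(1/\ell)$, and $|h|\le\beta\ell$. Taylor's formula with step $\sqrt\beta\,\ell$ gives $|\nabla h(x)|=O(\sqrt\beta)$. Let $p=\nabla d_j(x)$ and $q=\nabla d_{j+1}(x)$. As these are unit vectors,
$$p\cdot\nabla h=-\tfrac12|\nabla h|^2=O(\beta).$$
With $\zeta=\chi'h/\ell=O(\beta)$, differentiation of \eqref{local} gives, at $x$,
\begin{align*}
\nabla v&=(1+\zeta)p+\chi\nabla h,\\
D^2v&=(1+\zeta-\chi)D^2d_j+\chi D^2d_{j+1}+\frac{\chi'}\ell\,(p\otimes\nabla h+\nabla h\otimes p)+\frac{\chi''h}{\ell^2}\,p\otimes p .
\end{align*}
Hence $|\nabla v|^2=1+O(\beta)$ and $\nabla v\cdot\nabla h=O(\beta)$. Moreover $\nabla v$ differs from each of $p$ and $q$ by $O(\sqrt\beta)$, while $D^2d_j\,p=D^2d_{j+1}\,q=0$. Each term of $D^2v$ therefore contributes $O(\beta/\ell)$ to $\Delta_\infty v$.

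Since $v\le\ell$ in this second case, in both cases
$$f:=|\nabla v|^4+\frac{v}{\alpha-1}\,\Delta_\infty v=1+O(\beta_j),$$
with a constant depending only on $\gamma$. A direct computation gives $\Delta_\infty u=fu^\gamma$ in $\Omega_+$. We choose $\eta$ so small that $f>0$ and $|\log f(x)|\le\frac12\sigma(\ell_{j+1}/8)$. As $\ell_{j+1}/8\le d(x)\le\dist(x,\Gamma)$, it follows that $\omega\le\sigma$, and that $f\to1$ at $\Gamma$ if $\sigma(0+)=0$.

Finally, $v\le2\dist(\cdot,\Gamma)$, $\nabla v$ is bounded and $\alpha>1$. So $u\in C^1(\R^2)$ with $\nabla u=0$ on $Z$, and Definition \ref{sol}(ii) holds.

\medskip
\noindent{\it Claim} 2: $\HH^1(\Gamma)\ge L_j/2$ and $|\Gamma^{\ell_j}|\ge\ell_jL_j$ for every $j$.

By \eqref{tail}, $\Gamma\subset\{0\le d_j\le2a_j\}$, and in particular $\Gamma$ is compact. Along each normal segment of length $3a_j$ that goes from $\partial D_j$ into $D_j$, the function $d$ passes from a nonpositive to a positive value. So each such segment meets $\Gamma$. The nearest point projection onto $\partial D_j$ thus maps $\Gamma$ onto $\partial D_j$. It is locally $2$-Lipschitz in $\{|d_j|<\ell_j/2\}$, which gives the first inequality. Also $\Gamma^{\ell_j}$ contains $\{|d_j|<\ell_j/2\}$, whose area is $\ell_jL_j$.

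\medskip
Given $0<r<1$, choose $j\ge1$ with $\ell_j\le r<\ell_{j-1}$. Since $\sigma$ is nondecreasing and at most $1$,
$$\frac{\log N}{\eta}\sum_{i<j}\beta_i\ge\int_{\ell_{j+1}/8}^{\ell_1/8}\frac{\sigma(t)}t\,dt\ge\int_r^1\frac{\sigma(t)}t\,dt-\log(8N).$$
Together with \eqref{iter} and Claim 2, this proves \eqref{lower}. If the integral diverges as $r\to0$, then $L_j\to\infty$ and $\HH^1(\Gamma)=\infty$.
\end{proof}

\end{document}
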